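# Algebraicity of crystalline Tate loci at supersingular points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian scheme over $\bar{\mathbb F}_p[[t]]$ with supersingular special fibre. We prove that if the crystalline class of an algebraic cycle on a power of the special fibre extends over $\bar{\mathbb F}_p[[t]]$, then it remains a Tate class, crystalline and $\ell$-adic, in an algebraic family containing $A$. The codimension and the prime $p$ are arbitrary.

Dieudonné theory, in its classical form and in the logarithmic form of Kato [Ka], turns a family of abelian varieties in characteristic $p$ into a crystal. This paper concerns the way back. The class of a cycle on one fibre defines a formal locus, along which the class extends. Is this locus algebraic? Over $\mathbb C$, the corresponding statement is the algebraicity of Hodge loci [CDK]. We prove it in characteristic $p$ at supersingular points (Thm. 1.3).

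For divisors the answer is known, and Morrow [Mo] treats arbitrary smooth proper schemes. In higher codimension he lifts classes in $K_0$ to all infinitesimal neighbourhoods, which does not produce an algebraic locus. The closest constructions of algebraic loci are Shimura varieties of Hodge type [Ki] and the subvarieties which Bültel [Bü1], [Bü2] cuts out of them by endomorphisms. Our proof uses no lifting to characteristic zero. In 7.2 we give a locus whose defining classes cannot be lifted to Hodge classes.

The main step is a bound for the order of vanishing of Siegel modular forms along the formal locus (§5). It is proved on a Bott–Samelson space with normal crossing boundary. The passage from such a bound to a statement on fundamental groups follows ideas of Hartshorne [Ha], Nori [No], Napier–Ramachandran [NR] and Bost–Charles [BC]. Lemma 4.5 adapts a reduction of He–Zhou [HZ]. The results of [Ka] are not used in the proofs.

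There are two limitations. We do not treat non-supersingular special fibres, and we obtain Tate classes rather than cycles.

## 1. Tate loci; the main result

**1.1.** Let $k=\bar{\mathbb F}_p$. Let $(A_0,\lambda)$ be a polarized supersingular abelian variety over $k$, with covariant rational Dieudonné module $(N,F)$. Put $B=\mathrm{End}(A_0)\otimes\mathbb Q$. For a prime $v$, the algebra $B_v=B\otimes\mathbb Q_v$ is $\mathrm{End}(V_\ell A_0)$ if $v=\ell\ne p$, and $\mathrm{End}(N,F)$ if $v=p$.

Let $U$ be the $\mathbb Q$-group of elements of $B$ preserving $\lambda$. Since $U(\mathbb R)$ is compact, every connected $\mathbb Q$-subgroup of $U$ is reductive.

An *algebraic class* is a $\mathbb Q$-cycle on some power $A_0^r$, modulo numerical equivalence. The even cohomology of $A_0^r$ is generated by divisors. Hence algebraic classes form a $\mathbb Q$-structure on the Tate-twisted even $\ell$-adic and crystalline cohomology, on which $U$ acts algebraically [Mi].

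**1.2.** Let $A$ be an abelian scheme over a smooth connected $k$-variety $S$. Let $o$ be a geometric point of $S$, with a quasi-isogeny $A_0\to A_o$. We define Lie subalgebras $\mathfrak g_v\subset B_v$.

For $\ell\neq p$, let $\mathfrak g_\ell$ be the Lie algebra of the image of $\pi_1(S,o)$. For $p$, the Lie algebra of the geometric monodromy group of the overconvergent Dieudonné isocrystal $\mathcal E$ gives a direct summand of the $F$-isocrystal $\mathcal End(\mathcal E)$. Its fibre at $o$ has slope $0$, and $\mathfrak g_p$ is the space of Frobenius invariants of this fibre.

We use two known facts.

1.2.1. The $\mathfrak g_v$ are semisimple, and their dimension is independent of $v$ [D].

1.2.2. The centralizer of $\mathfrak g_v$ in $B_v$ is $B'\otimes\mathbb Q_v$, where $B'\subset B$ is the endomorphism algebra of the geometric generic fibre.

The second is the Tate conjecture for endomorphisms, due to Zarhin and Mori (see [MB]) and to de Jong [dJ2]. It applies to geometric monodromy because a power of Frobenius at a supersingular closed point is a scalar.

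Pullback can only decrease the $\mathfrak g_v$. By 1.2.1, a dominant pullback does not change them.

**Theorem 1.3.** *In 1.2, let $o\in S(k)$ and $A_o=A_0$. Let $\mathrm{Spec}\,k[[t]]\to S$ be a morphism with Zariski dense image which sends the closed point to $o$. Let $z$ be an algebraic class whose crystalline class extends to a horizontal section of the relative rational crystalline cohomology over $k[[t]]$. Then $\mathfrak g_vz=0$ for every prime $v$.*

In §2 we reduce this to Thm. 2.4, which is proved in §6 after the preparations in §§3–5.

**Corollary 1.4.** *Let $A$ be an abelian scheme over $k[[t]]$ with special fibre $A_0$, and let $z$ be an algebraic class whose crystalline class extends horizontally. After a finite extension of $k[[t]]$, $A$ is the pullback of an abelian scheme over a smooth $k$-variety on which the crystalline class and all $\ell$-adic classes of $z$ extend.*

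*Proof.* Choose a polarization and a level structure. Take a smooth alteration [dJ1] of the Zariski closure of the image in the moduli space. The classifying map lifts after a finite extension, and 1.3 applies. Finally, pass to a finite étale cover on which all arithmetic monodromy groups are connected ([D] 4.1.1). ∎

**1.5.** Thus the locus of $z$ is a union of branches of algebraic subvarieties. If the Tate conjecture holds for the powers of the generic fibre in 1.4, then $z$ is the specialization of a cycle.

The rationality of $z$ is essential. An automorphism of the $p$-divisible group of a supersingular elliptic curve gives a $\mathbb Q_p$-combination of divisor classes on the square of the curve. Its locus is the graph of the induced automorphism of the deformation space. There are uncountably many such graphs, and only countably many are algebraic.

## 2. Arcs with group structure

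Fix a connected $\mathbb Q$-subgroup $H\subset U$, with Lie algebra $\mathfrak h$.

**Lemma 2.1.** *Let $R$ be a $k$-algebra, $J$ a nil ideal, and $G$ a $p$-divisible group over $R$. Every quasi-isogeny $A_0[p^\infty]\to G$ over $R/J$ lifts uniquely to $R$.*

*Proof.* For nilpotent $J$ this is Drinfeld's rigidity lemma. In general, replace $A_0[p^\infty]$ by an isogenous group $G_0$ with $\mathrm{Ker}(\mathrm{Fr}^2)=G_0[p]$.

For groups with this property, $\Phi=p^{-1}\mathrm{Fr}^2$ is an isomorphism onto the Frobenius twist, and every homomorphism satisfies $f=\Phi^{-j}f^{(p^{2j})}\Phi^j$. On $p^r$-torsion and for large $j$, the right side makes sense for $f$ given modulo $J$, and depends only on $f$ modulo $J$. Indeed, the data descend modulo a finitely generated subideal of $J$, which a power of Frobenius kills. Hence homomorphisms between such groups lift uniquely. This gives uniqueness in the lemma.

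For existence, a multiple of the inverse quasi-isogeny identifies $G_0$ with a quotient $G/G'$ over $R/J$. The finite subgroup $G'$ and the equality $\mathrm{Ker}(\mathrm{Fr}^2)=(G/G')[p]$ descend to $R/J_0$ for some finitely generated $J_0\subset J$. So the quasi-isogeny lifts to $R/J_0$, and then to $R$ because $J_0$ is nilpotent. ∎

**2.2.** For a perfect $k$-algebra $R$, put $LH(R)=H(W(R)[1/p])$. This group acts on $N_R=N\otimes_{W(k)}W(R)$, and $Fg=\sigma(g)F$.

For $g\in LH(R)$, a *$g$-lattice* is a finite projective $W(R)$-lattice $M\subset N_R$ with $pM\subset gF(M)\subset M$. By Gabber's theorem [La], it is the Dieudonné module of a $p$-divisible group $G_M$ over $R$.

Let $\mathfrak a\subset R$ be a finitely generated ideal and put $\bar R=R/\sqrt{\mathfrak a}$. Suppose given $h\in LH(\bar R)$ with $g=h^{-1}\sigma(h)$ over $\bar R$. Then $h^{-1}$ is a quasi-isogeny $A_0[p^\infty]\to G_M$ over $\bar R$, and by 2.1 it lifts to every $R/\mathfrak a^r$. We obtain compatible abelian schemes over the $R/\mathfrak a^r$, with $p$-divisible group $G_M$ and with a $p$-power quasi-isogeny from $A_0$.

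The group $H$ preserves the pairing of $\lambda$. By the uniqueness in 2.1, $p^c\lambda$ therefore defines a polarization on these abelian schemes whenever $p^c$ times the pairing is integral on $M$.

Let $\mathcal A$ be the moduli scheme over $k$ of polarized abelian varieties of the resulting degree, with a symplectic identification of the prime-to-$p$ Tate module with that of $A_0$. It carries the Hecke action of $U(\mathbb A_f^p)$. For small compact open $K$, the map $\mathcal A\to\mathcal A_K=\mathcal A/K$ is a pro-étale $K$-torsor, $\mathcal A_K$ is of finite type, and the Hodge line bundle $\omega$ on it is ample [MB].

We have constructed a morphism from the $\mathfrak a$-adic completion of $\mathrm{Spec}\,R$ to $\mathcal A$. It has the following property.

2.2.1. For $\gamma\in H(\mathbb Q)$, replacing $h$ by $\gamma h$ composes this morphism with the Hecke action of $\gamma$.

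**2.3.** Let $O$ be a perfect complete valuation ring of rank one over $k$, with fraction field $C$ and residue field $\kappa$. An *$H$-arc* is a triple $(g,M,h)$ as in 2.2, for $R=O$ and $\mathfrak a$ generated by a pseudo-uniformizer. It defines a point of $\mathcal A(O)$.

We may enlarge $O$ so that $C$ is algebraically closed. The abelian scheme of the arc is then a pullback along a dominant map from $\mathrm{Spec}\,O$ to a smooth variety, by [dJ1]. Applying 1.2 at the closed point, we obtain the algebras $\mathfrak g_v\subset B_v$ of the arc. They are independent of the choices. They do not depend on $M$, since changing $M$ changes the abelian scheme by an isogeny.

**Theorem 2.4.** *For every $H$-arc and every prime $v$, we have $\mathfrak g_v\subset\mathfrak h\otimes\mathbb Q_v$.*

**2.5.** We deduce 1.3 from 2.4. Choose $\lambda$ to be the restriction of a polarization of $A$. Let $\tilde H\subset U$ be the stabilizer of $z$, and let $H$ be its identity component.

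Let $\mathbf M$ be the value of the Dieudonné crystal on $W(k)[[t]]$, and let $\tilde z$ be the horizontal extension of $z$. By uniqueness of horizontal extensions, $\tilde z$ is Frobenius invariant.

Let $P$ be the scheme over $W(k)[[t]][1/p]$ of symplectic isomorphisms from $N$ to $\mathbf M[1/p]$ which carry $z$ to $\tilde z$. The $U$-orbit of $z$ is closed because $U(\mathbb R)$ is compact [Bi]. Over the larger ring $W(k)[1/p][[t]]$, the connection identifies $\tilde z$ with $z$. So $\tilde z$ lies in this closed orbit, and $P$ is an $\tilde H$-torsor with Frobenius structure.

Let $C$ be the completed algebraic closure of $k((t))$. Pull $P$ back to $W(O)[1/p]$ by $t\mapsto[t]$. We use Anschütz's theorem [An] that torsors under parahoric groups on the punctured spectrum of $W(O)$ are trivial.

The finite étale algebra of $P/H$ has a Frobenius-stable lattice over $W(C)$, namely its maximal order. By the case of $\mathrm{GL}_n$, this extends to a lattice over $W(O)$ on which Frobenius is bijective. That lattice has an invariant basis since $O$ is strictly henselian. Hence $P/H$ is constant, and its point at $t=0$ gives a Frobenius-stable reduction of $P$ to $H$.

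This $H$-torsor is trivial over $W(C)[1/p]$ by Steinberg's theorem. It is therefore trivial, by Beauville–Laszlo gluing and [An]. A trivialization reducing to the identity on $N$ presents $\mathbf M\otimes W(O)$ as a $g$-lattice, with $g=1$ over $k$. By the uniqueness in 2.1, the resulting $H$-arc has abelian scheme $A\otimes O$. Now 2.4 gives 1.3.

## 3. Bott–Samelson families; definitions

**3.1.** Let $I\subset LH$ be a $\sigma$-stable Iwahori subgroup, regarded as a perfect group scheme, and let $W_a$ be the affine Weyl group. The flag variety $LH/I$ is an increasing union of perfections of projective varieties [BS]. An element $w$ is *$\sigma$-straight* if $\ell(w\sigma(w)\cdots\sigma^{r-1}(w))=r\ell(w)$ for all $r\geq1$.

We use the following results of He over algebraically closed residue fields ([He] 3.7, 4.5; see also [HZ] for mixed characteristic).

3.1.1. Every $\sigma$-conjugacy class with trivial Kottwitz invariant contains a representative $\dot w$ of a $\sigma$-straight $w\in W_a$.

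3.1.2. For such $w$, the group $I$ acts transitively on $I\dot wI$ by $\sigma$-conjugation.

Fix a $\sigma$-straight $w\in W_a$, $w\neq1$, such that the slopes of $\dot wF$ lie in $[0,1]$. Fix a reduced expression $w=s_1\cdots s_n$. Let $P_j\supset I$ be the parahoric subgroup attached to $s_j$, so that $P_j/I$ is a perfect projective line.

**3.2.** Put
$$Y=P_1\times\cdots\times P_n,\qquad Y^\circ=\prod_j(P_j\smallsetminus I).$$
Choose a function $\delta_j$ on $P_j$ with zero set $I$, and put $\delta=\prod_j\delta_j$. An element $\theta=(\theta_0,\dots,\theta_{n-1})$ of $I^n$ acts on $Y$ by
$$g_j\mapsto\theta_{j-1}^{-1}g_j\theta_j,\qquad\text{where }\theta_n=\sigma(\theta_0).$$
By 3.1.2, this action is transitive on the geometric points of $Y^\circ$.

**3.3.** Fix an $I$-stable lattice $\Lambda\subset N$. At a geometric point of $Y^\circ$ there is a smallest $g_1\cdots g_n$-lattice containing $\Lambda$. By 3.2, the length $e_0$ of its quotient by $\Lambda$ is independent of the point.

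Let $Y'\to Y$ parametrize the $g_1\cdots g_n$-lattices containing $\Lambda$ with quotient of length $e_0$. By the projectivity of the Witt vector Grassmannian [BS], this morphism is perfectly proper. It is $I^n$-equivariant. Over $Y^\circ$ it is bijective on geometric points, hence an isomorphism of perfect schemes.

The $p$-divisible group on $Y'$ has a Hodge line bundle $\omega$. Each of $Y^\circ$ and $I^n$ is the product of a perfect torus and a limit of perfect affine spaces. So $\omega$ has a trivialization $\eta$ over $Y^\circ$. By the description of units on such schemes, $\theta^*\eta=\chi(\theta)\eta$ for a character $\chi$ of $I^n$.

**3.4.** Put
$$T=\{(h_0,\dots,h_n)\in LH^{n+1}\mid h_{j-1}^{-1}h_j\in P_j,\ h_n=\sigma(h_0)\},\qquad X=T/I^n.$$
Thus $X$ consists of chains of flags $x_j=h_jI$ with $x_n=\sigma(x_0)$. The formula $g_j=h_{j-1}^{-1}h_j$ defines an $I^n$-equivariant map $T\to Y$. The group $H(\mathbb Q_p)$ acts on $T$ and $X$ from the left.

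A *family* consists of a perfect $k$-algebra $R$, complete for a finitely generated ideal $\mathfrak a$, a point $g\in Y(R)$, and a lifting $h\in T(\bar R)$ of its reduction.

Applying 2.2 with $h_0$ to the affine open subsets of $Y'_R=Y'\times_Y\mathrm{Spec}\,R$, we get a morphism from the completion $\widehat{Y'_R}$ to $\mathcal A$. If $R=O$ is a valuation ring as in 2.3 and $\delta\ne0$ in $O$, then $Y'_O$ has a unique section. In this case the family defines an $H$-arc.

**Proposition 3.5.** *There is a constant $c_0$ with the following property. To every family and every $f\in\Gamma(\mathcal A,\omega^m)$, $m\ge1$, one can attach an element $\mathrm{ev}(f)\in\delta^{-c_0m}R\subset R[1/\delta]$ such that:*

(1) *$\mathrm{ev}$ commutes with continuous base change.*

(2) *Transforming the family by $\theta\in I^n(R)$ multiplies $\mathrm{ev}(f)$ by $\chi(\theta)^{-m}$. Transforming it by $\gamma\in H(\mathbb Q)$ replaces $\mathrm{ev}(f)$ by $\mathrm{ev}(\gamma^*f)$.*

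(3) *If $R=O$ and $\delta\neq0$, then $\mathrm{ev}(f)$ is the value of $f/\eta^m$ at the generic point of the arc.*

*Proof.* By [BS] 4.6, the cone of $R\to R\Gamma(Y'_R,\mathcal O)$ does not change when $R$ is replaced by $R/(\delta^{1/p^\infty})$. So $\delta$ acts as zero on this cone, and on its derived completion. For perfect rings, derived and classical completion agree ([ČS] 2.1.11). Therefore the kernel and cokernel of $R\to\Gamma(\widehat{Y'_R},\mathcal O)$ are killed by $\delta$.

For some $c$, the map $\delta^c\eta^{-1}$ extends to a homomorphism $\omega\to\mathcal O$ on $Y'$. Apply its $m$-th power to the pullback of $f$, and divide by $\delta^{cm}$. This gives an element of $\delta^{-cm-1}R$. The three properties follow from the construction and 2.2.1. ∎

**Lemma 3.6.** *Let $(g,M,h)$ be an $H$-arc with $C$ algebraically closed, and assume that $g$ is $\sigma$-conjugate to $\dot w$ over $C$. After a change of $M$, the arc comes from a family over $O$ with $\delta\ne0$.*

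*Proof.* Since the flag variety is ind-proper, $LH(C)=LH(O)I(C)$. So after $\sigma$-conjugation over $O$, we may assume that $g\in I(C)\dot wI(C)$. By properness of the Bott–Samelson variety, $g=g_1\cdots g_n$ with $g_j\in P_j(O)$. Put $h_j=hg_1\cdots g_j$ over $\kappa$. ∎

## 4. Bott–Samelson families; local charts

**4.1.** A *vertex* is a point of $X$ with $x_0=\cdots=x_n$. By Lang's theorem, the vertices form the set $H(\mathbb Q_p)/I(k)^\sigma$.

For lines, and from 4.5 to the end of §5, we assume the following condition.

4.1.1. $H_{\mathbb Q_p}$ is the Weil restriction of a split group over a finite extension of $\mathbb Q_p$, with residue field of order $q=p^d$. The element $w$ lies in the first of the $d$ factors of $W_a$ which $\sigma$ permutes cyclically.

Projection to the first factor then identifies $X$ with the analogous space of chains for the split group and its $q$-Frobenius.

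An *$i$-line* is a connected component of the locus where $x_{j-1}=x_j$ for all $j\ne i$. It is a perfect projective line of type $s_i$ in the flag variety of the split group. In a coordinate $y$ rational over $\mathbb F_q$, we have
$$x_0=\cdots=x_{i-1}=y,\qquad x_i=\cdots=x_n=y^q.$$
It contains $q+1$ vertices. Every vertex lies on one $i$-line for each $i$.

**4.2.** Let $Z$ be a vertex or an $i$-line. Put $J=\{1,\dots,n\}$ in the first case and $J=\{j\mid j\ne i\}$ in the second. Let $T_Z\subset T$ be the inverse image of $Z$, and let $Y_J\subset Y$ be defined by $g_j\in I$ for $j\in J$.

The map $T_Z\to Y_J$ is a pullback of the Lang covering of $I$, respectively of the parahoric group generated by the $\sigma$-conjugates of $P_i$. Hence it is pro-finite étale, and $T_Z$ is affine. As an $I^n$-torsor over $Z$, the scheme $T_Z$ is integral.

Let $t_j$ be an affine coordinate on $P_j/I$, given by a root subgroup of the reductive quotient and vanishing at the origin. Choose a section $\iota_j:\mathbb A^1\to P_j$ over this chart with $\iota_j(0)=1$. Let $R_Z$ be the $(t_j)$-adic completion of
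$$\mathcal O(T_Z)[\,t_j^{1/p^\infty}\mid j\in J\,].$$
Its elements are series $\sum_u f_ut^u$ with finitely many exponents in each bounded set.

If $\bar g$ is the tautological point of $Y(T_Z)$, we get a family over $R_Z$ by putting $g_j=\iota_j(t_j)\bar g_j$ for $j\in J$ and $g_j=\bar g_j$ otherwise. Denote its evaluation map by $\mathrm{ev}_Z$.

*This family is universal among families for which $h$ factors through $T_Z$.* Indeed, in such a family $g_j$ has a unique expression $\iota_j(t_j)\bar g_j$ with $t_j\in\sqrt{\mathfrak a}$ and $\bar g_j\in I(R)$, for $j\in J$. Since $(R,\sqrt{\mathfrak a})$ is henselian, $h$ lifts uniquely to a point of $T_Z(R)$ over $\bar g$.

In particular, $\theta\in I^n(k)$ acts on $R_Z$. It acts on $t_j$ by a fractional linear transformation fixing $0$. On the coefficients it acts by translation, modulo terms of positive degree.

For $j\in J$, the function $\delta_j$ is a unit times a power of $t_j$. So $\mathrm{ev}_Z(f)$ is a Laurent series. If $Z$ is an $i$-line, its coefficients lie in $\mathcal O(T_Z)[1/\delta_i]$. Its *support* is the set of exponents with nonzero coefficient.

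**Lemma 4.3.** *Let $x$ be a vertex on an $i$-line $Z$. Then $\mathrm{ev}_x(f)$ is obtained from $\mathrm{ev}_Z(f)$ by expanding each coefficient in powers of $t_i$. This expansion is injective, and $t_i$ is a unit times a local coordinate of $Z$ at $x$. In particular, the support of $\mathrm{ev}_Z(f)$ is the projection of that of $\mathrm{ev}_x(f)$.*

*Proof.* The classifying map $R_Z\to R_x$ sends $t_j$ to $t_j$ for $j\ne i$. It sends $\mathcal O(T_Z)$ into the series in $t_i$ alone. By the lifting property in 4.2, the latter map is completion along $T_x$, so it is injective.

The flags $x_{i-1}$ and $x_i$ have coordinates $0$ and $t_i$ in the frame $h_{i-1}$. Hence $t_i$ is a unit times $y^q-y$. ∎

**4.4.** Fix $a\in\mathbb R_{>0}^n$ with $\mathbb Q$-linearly independent entries. For a vertex $x$, define a valuation on $R_x$ by
$$\mathrm{val}\Big(\sum f_ut^u\Big)=\min\{\langle a,u\rangle\mid f_u\ne0\}.$$
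The completed valuation ring carries an $H$-arc, which we call the *generic arc* at $x$. Let $\mathcal V_x\subset\mathcal A$ be the reduced Zariski closure of its image. By 3.5 (3),

4.4.1. $f$ vanishes on $\mathcal V_x$ if and only if $\mathrm{ev}_x(f)=0$.

The residue field of the valuation is the function field of $T_x$. The group $I^n(k)$ preserves the valuation and the map to $\mathcal A$, and it acts transitively on $T_x(k)$. Hence:

4.4.2. The closed point of the generic arc maps to a $k$-point of $\mathcal A$.

We also have $\mathcal V_{\gamma x}=\gamma\mathcal V_x$ for $\gamma\in H(\mathbb Q)$.

**Lemma 4.5.** *Every geometric point of $X$ is joined to a vertex by a chain of curves.*

*Proof.* We prove this for arbitrary words in the simple reflections of the split group, by induction on the length.

A cyclic shift of the word gives an isomorphism of spaces which preserves vertices. Forgetting the intermediate flags in a subword $ss$, or in one side of a braid relation, gives a proper surjection with connected fibres, and vertices lift to vertices. So the assertion is unchanged by cyclic shifts, braid moves and the move $ss\mapsto s$.

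We use the theorem of He–Nie ([HN]; [He] §§2–3). By conjugations by simple reflections which do not increase length, every element can be brought to the form $w_1w_2$, where $w_1$ lies in a finite standard parabolic subgroup, $w_2$ is straight, and $I\dot w_1\dot w_2I$ lies in the $\sigma$-conjugacy class of $\dot w_2$. Each nontrivial such conjugation is realized by braid moves and a cyclic shift. A non-reduced word acquires a subword $ss$ after braid moves. So by induction we may assume that our word is a reduced expression of $w_1w_2$.

If $x_{j-1}=x_j$ for some $j$, the point belongs to the space of a shorter word. Otherwise $\dot w_2$ lies in the trivial $\sigma$-conjugacy class, so $w_2=1$. The letters of the word then generate a finite group. By Lang's theorem, the point lies on a compactified Deligne–Lusztig variety of full support for the corresponding finite reductive group. That variety contains vertices and is irreducible [BR]. ∎

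**Proposition 4.6.** (1) *If $x,x'$ are vertices on a line, then $\mathcal V_x=\mathcal V_{x'}$.*

(2) *Every arc coming from a family over $O$ with $\delta\ne0$ lies in some $\mathcal V_x$.*

*Proof.* (1) follows from 4.3 and 4.4.1, since $\omega$ is ample.

For (2), assume that $\kappa$ is algebraically closed and choose a coefficient field $\kappa\subset O$. Say that $f$ *vanishes at* $x\in X(\kappa)$ if $\mathrm{ev}(f)=0$ for every family over a $\kappa$-algebra with $h$ lying over $x$. At a vertex, this means that $f$ vanishes on $\mathcal V_x$, by 4.2. By 4.5, it suffices to show that vanishing at $x$ implies vanishing at $x'$ when both lie on an irreducible curve.

Take an affine open $\mathrm{Spec}\,R_1$ of the perfect normalization of this curve which contains points over $x$ and $x'$, and over which $T$ has a section $h^1$. We use the names $x,x'$ for these two points. Let $g^1$ be the image of $h^1$ in $Y$.

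Let $(R,\mathfrak a,g,h)$ be a family over $x'$. After applying an element of $I^n(R)$, we may assume $h=h^1(x')$. Over the $\mathfrak a$-adic completion $R'$ of $R_1\otimes_\kappa R$, the elements
$$g^1_j\cdot g_j^1(x')^{-1}g_j$$
together with $h^1$ form a family. It specializes at $x'$ to the given one.

Let $R''$ be the further completion of $R'$ along $x$. The map $R'\to R''$ is injective, since each $R_1\otimes_\kappa R/\mathfrak a^r$ is a free $R_1$-module. By hypothesis $\mathrm{ev}(f)=0$ over $R''$. So $\mathrm{ev}(f)=0$ over $R'$, and hence over $R$. ∎

## 5. A bound for orders of vanishing

**Theorem 5.1.** *There is a constant $c_1$ with the following property. Let $\Omega$ be a nonempty set of vertices which contains all vertices of every line meeting it. Let $\Gamma_0\subset H(\mathbb Q)$ be a subgroup acting on $\Omega$ with finitely many orbits. Let $f\in\Gamma(\mathcal A,\omega^m)$, $m\geq1$, be $\Gamma_0$-invariant, with $\mathrm{ev}_x(f)\ne0$ for all $x\in\Omega$. Then*
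$$\mathrm{val}(\mathrm{ev}_x(f))\le c_1m\quad\text{for some }x\in\Omega.$$

The constant does not depend on the level of $f$. We give the proof in 5.5, after 5.2–5.4.

**5.2.** Let $\alpha_j$ be the vector part of the simple affine root of $s_j$. Define an $n\times n$ matrix $Q$ by
$$Q_{ij}=\begin{cases}\langle\alpha_j,\alpha_i^\vee\rangle& j<i,\\ q+1& j=i,\\ q\langle\alpha_j,\alpha_i^\vee\rangle& j>i.\end{cases}$$

On the flag variety, the tangent line bundle to the lines of type $s_j$ is the line bundle attached to $\alpha_j$. It has degree $\langle\alpha_j,\alpha_i^\vee\rangle$ on a line of type $s_i$. Let $\mathcal N_j$ be its pullback to $X$ by $x_{j-1}$. By 4.1, for $j\neq i$ the degree of $\mathcal N_j$ on an $i$-line is $Q_{ij}$.

**Lemma 5.3.** *All principal minors of $Q$ are positive.*

*Proof.* A principal submatrix is the matrix of a subword, so it suffices to treat $\det Q$ for an arbitrary word. Write
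$$Q=(1+Q^-)+q(1+Q^+),$$
where $Q^-$ and $Q^+$ are the strictly lower and upper triangular parts of the matrix $(\langle\alpha_j,\alpha_i^\vee\rangle)_{i,j}$.

Define reflections of $\mathbb R^n$ by $r_i(u)=u-\langle\sum_ju_j\alpha_j,\alpha_i^\vee\rangle e_i$, and put $r=r_1\cdots r_n$. Computing the coordinates of $r(u)$ from the last to the first gives the classical identity $(1+Q^+)r=-(1+Q^-)$. Hence $\det Q=\det(q-r)$.

The $r_i$ act trivially on the kernel of $u\mapsto\sum u_j\alpha_j$, and through the finite Weyl group on its image. So the eigenvalues of $r$ are roots of unity. Since $q>1$, the determinant is positive. ∎

**Lemma 5.4.** *There is a constant $c_2$, depending only on $Q$, with the following property. Let $\beta>0$ and let $\Delta\subset\mathbb R_{\ge0}^n$ be nonempty. Assume:*

5.4.1. *For all $u\in\Delta$, all $i$ and all $\varepsilon>0$, there is $u'\in\Delta$ with $(Qu')_i\le\beta$ and $u'_j<u_j+\varepsilon$ for $j\ne i$.*

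*Then $\Delta$ has a point whose coordinates are all at most $c_2\beta$.*

*Proof.* A real matrix with positive principal minors sends some positive vector to a positive vector [GN]. So for each nonempty $J\subset\{1,\dots,n\}$ we can fix $b^J\ge0$ with support $J$ and $(Qb^J)_i\ge1$ for $i\in J$.

Start with $J_1=\{1,\dots,n\}$, $y^0=0$ and $\Delta_0=\Delta$. For $l=1,\dots,n$, let $\rho_l\ge0$ be the largest number such that every point of $\Delta_{l-1}$ is coordinatewise at least
$$y^l=y^{l-1}+\rho_lb^{J_l}.$$
By maximality, there is $j_l\in J_l$ for which $y^l_{j_l}$ is the infimum of the $j_l$-th coordinate on $\Delta_{l-1}$. Put
$$J_{l+1}=J_l\smallsetminus\{j_l\},\qquad \Delta_l=\{u\in\Delta_{l-1}\mid u_{j_l}<y^l_{j_l}+\beta\}.$$

Let $i=j_n$ and $y=y^n$. The nonempty set $\Delta_{n-1}$ is defined in $\Delta$ by strict upper bounds on the coordinates other than $i$. By 5.4.1, it has a point $u$ with $(Qu)_i\le\beta$. We have $u\ge y$, and $u_j-y_j<\beta$ for $j\ne i$. Since $i$ belongs to every $J_l$,
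$$\beta\ \ge\ (Qu)_i\ \ge\ \sum_l\rho_l+(q+1)(u_i-y_i)-\beta\sum_{j\ne i}|Q_{ij}|.$$
This bounds the $\rho_l$ and $u_i-y_i$, and hence $u$, by a constant times $\beta$. ∎

**5.5.** We prove 5.1. Let $\mathcal S\subset\mathbb R^n$ be the union of the supports of the $\mathrm{ev}_x(f)$ for $x\in\Omega$. By 3.5, these supports depend only on the $\Gamma_0$-orbit of $x$, and all coordinates on $\mathcal S$ are at least $-c_3m$ for a constant $c_3$.

Fix $i$, and let $a'=(a'_j)_{j\ne i}$ have positive, $\mathbb Q$-linearly independent entries. We first show that, for a constant $c_4$:

5.5.1. The function $\sum_{j\ne i}a'_ju_j$ attains its minimum on $\mathcal S$ at a point $u$ with $(Qu)_i\le c_4m$.

By 4.3 and the finiteness of $\Gamma_0\backslash\Omega$, the minimum is attained by the leading term $\phi\prod_{j\ne i}t_j^{u_j}$ of $\mathrm{ev}_Z(f)$, for some $i$-line $Z$ meeting $\Omega$. Here leading terms are taken with respect to $a'$.

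By 3.5 (2) and the description of the action in 4.2, this term transforms under $I^n$ by $\chi^{-m}$. To first order, $t_j$ transforms as the fibre coordinate of $\mathcal N_j$. So $\phi$ is a nonzero rational section on $Z$ of
$$\mathcal L^m\otimes\bigotimes_{j\ne i}\mathcal N_j^{-u_j},$$
where $\mathcal L$ is the line bundle determined by $\chi$. Exponents in $\mathbb Z[1/p]$ make sense because $Z$ is perfect.

This section is regular outside the $q+1$ vertices of $Z$. Hence at one of them its order $u_i$ satisfies
$$(q+1)u_i\le m\deg_Z\mathcal L-\sum_{j\ne i}Q_{ij}u_j.$$
By 4.3, $u\in\mathcal S$. The degree of $\mathcal L$ depends only on $i$, so 5.5.1 follows.

Let $\Delta\subset\mathbb R^n_{\geq0}$ be the convex hull of $\mathcal S+c_3m(1,\dots,1)$. Then 5.5.1 holds for $\Delta$ with a bound $\beta=c_5m>0$.

We check 5.4.1. Let $\pi$ forget the $i$-th coordinate, and let $\Delta'$ be the closure of
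$$\pi\{u'\in\Delta\mid(Qu')_i\le\beta\}+\mathbb R_{\ge0}^{n-1}.$$
Suppose that $\pi(u)\notin\Delta'$ for some $u\in\Delta$. Since $\Delta'$ is convex, there is $a'\ge0$ with $\langle a',\pi(u)\rangle<\inf_{\Delta'}\langle a',\cdot\rangle$. This inequality persists when the entries of $a'$ are slightly increased, so we may take them positive and linearly independent. That contradicts 5.5.1.

By 5.4, the minimum of $\langle a,\cdot\rangle$ on $\Delta$, and hence on $\mathcal S$, is at most a constant times $m$. This proves 5.1.

## 6. Monodromy

**6.1.** We begin the proof of 2.4. Choose a totally real field $E$ such that $E\otimes\mathbb Q_p$ is a field which splits $H$. It exists by weak approximation and Krasner's lemma.

Replace $A_0$ by $A_0\otimes\mathcal O_E$, polarized by means of the trace form. Replace $H$ by $\mathrm{Res}_{E/\mathbb Q}H_E$, and tensor the arc with $\mathcal O_E$. The algebra $\mathfrak g_v$ becomes $\mathfrak g_v\otimes1$, so it suffices to treat the new arc.

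The class of $g$ over $C$ has trivial Kottwitz invariant, since its specialization does. If the class is trivial, the argument of 3.6 and Lang's theorem reduce to $g=1$. The abelian scheme is then isogenous to a constant one, and $\mathfrak g_v=0$.

Otherwise, by Shapiro's lemma and 3.1.1 for the split group, the class has a $\sigma$-straight representative $w$ satisfying 4.1.1. By 3.6 and 4.6, we may assume that the arc lies in $\mathcal V=\mathcal V_x$ for a vertex $x$.

Fix a small level $K$. Let $D\subset K$ be the stabilizer of $\mathcal V$, and put $\Gamma_0=H(\mathbb Q)\cap D$.

**Proposition 6.2.** *The closure of $\Gamma_0$ has finite index in $D$.*

*Proof.* Let $\Omega$ be the set of vertices $x'$ with $\mathcal V_{x'}=\mathcal V$. Since $H(\mathbb R)$ is compact, $H(\mathbb Q)\cap K$ has finitely many orbits on the set of all vertices. An element of this group which carries one point of $\Omega$ to another lies in $\Gamma_0$. With 4.6 (1), this shows that $\Omega$ and $\Gamma_0$ satisfy the hypotheses of 5.1.

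Choose representatives of $\Gamma_0\backslash\Omega$. By 4.4.2, their generic arcs have closed points $y_1,\dots,y_\nu\in\mathcal V(k)$.

Let $K'$ be an open subgroup with $\Gamma_0\subset K'\subset K$. Write $\mathcal V_K$ and $\mathcal V_{K'}$ for the images of $\mathcal V$. The morphism $\mathcal V_{K'}\to\mathcal V_K$ is finite and unramified, of generic degree $d'=[D:D\cap K']$. It suffices to bound $d'$ independently of $K'$.

Let $e=\dim\mathcal V_K$. Choose $e+1$ sections of some $\omega^{m_0}$ on $\mathcal A_K$ whose ratios give a transcendence basis of $k(\mathcal V_K)$. Choose $d'$ sections of some $\omega^{m_1}$ on $\mathcal A_{K'}$ which are linearly independent over $k(\mathcal V_K)$ at the generic point of $\mathcal V_{K'}$. Multiplying the latter by monomials of degree $m$ in the former, we get a space
$$\mathcal P_m\subset\Gamma(\mathcal A_{K'},\omega^{m_0m+m_1}),\qquad\dim\mathcal P_m=d'\binom{m+e}{e}.$$
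No nonzero element of $\mathcal P_m$ vanishes on $\mathcal V$.

Vanishing to order $r\geq1$ on $\mathcal V_{K'}$ at all the $y_j$ imposes at most $c_6r^e$ linear conditions. For such an $f\in\mathcal P_m$, we have at each chosen vertex
$$\mathrm{val}(\mathrm{ev}(f))\ge\varepsilon r-c_7(m_0m+m_1),$$
with $\varepsilon>0$. The constants $c_6,c_7,\varepsilon$ do not depend on $K'$, because the complete local rings of $\mathcal V_{K'}$ are quotients of those of $\mathcal V_K$.

Take $r=c_8m$, where $c_8$ is an integer with $\varepsilon c_8>(c_1+c_7)m_0$. For large $m$, Thm. 5.1 shows that no nonzero $f$ satisfies all the conditions. Therefore
$$d'\binom{m+e}{e}\le c_6(c_8m)^e.$$
Letting $m\to\infty$ gives $d'\le e!\,c_6c_8^e$. ∎

**Lemma 6.3.** *In the situation of 1.2, let $\ell\ne p$. Assume that $H$ normalizes $\mathfrak g_\ell$ and $\mathfrak g_p$, and that $\mathfrak g_\ell\subset\mathfrak h\otimes\mathbb Q_\ell$. Then $\mathfrak g_p\subset\mathfrak h\otimes\mathbb Q_p$.*

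*Proof.* The trace form of $B$ is nondegenerate on the semisimple subalgebra $B'$ of 1.2.2. Put $\mathfrak n=\mathfrak h\cap B'^\perp$, and let $v\in\{\ell,p\}$.

Since $\mathfrak g_v$ is semisimple, it is orthogonal to its centralizer $B'\otimes\mathbb Q_v$, and its normalizer is the direct sum of the two. Hence $\mathfrak n\otimes\mathbb Q_v\subset\mathfrak g_v$. For $v=\ell$ this is an equality by the last hypothesis. By 1.2.1, it is an equality for $v=p$. ∎

**6.4.** We finish the proof of 2.4. Let $y\in\mathcal V(\kappa)$ be the closed point of the arc. Choose a smooth alteration $S\to\mathcal V_K$, and a connected component $\tilde S$ of $S\times_{\mathcal A_K}\mathcal A$ which maps onto $\mathcal V$.

The arc lifts to $\tilde S$. So its algebras $\mathfrak g_v$ are contained in the algebras $\mathfrak g_v(S,o)$ of 1.2, for some point $o$ of $\tilde S$ over $y$.

For $\ell\ne p$ and every such $o$, the algebra $\mathfrak g_\ell(S,o)$ is the Lie algebra of the image of $D$ in $U(\mathbb Q_\ell)$. By 6.2, it lies in $\mathfrak h\otimes\mathbb Q_\ell$.

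Fix $\ell$, and let $\Sigma$ be the set of pairs $(\mathfrak g_\ell(S,o),\mathfrak g_p(S,o))$ for $o$ over $y$. On each connected component of the fibre of $S\to\mathcal V_K$ over $y$, the Dieudonné isocrystal is constant, and so are the direct summands of its endomorphism isocrystal. Hence $\Sigma$ is finite. It does not depend on $K$, $S$ or $\tilde S$, since any two choices are dominated by a third.

An element $\gamma\in H(\mathbb Q)$ sufficiently close to $1$ in $H(\mathbb Q_p)$ fixes the vertex $x$ and the lattice of $y$. By 2.2.1, its Hecke action preserves $\mathcal V$ and $y$. So conjugation by $\gamma$ permutes $\Sigma$.

These $\gamma$ form a Zariski dense subgroup of the connected group $H$. Hence $H$ normalizes every member of $\Sigma$, and 6.3 gives $\mathfrak g_p(S,o)\subset\mathfrak h\otimes\mathbb Q_p$. This proves 2.4, and with it 1.3.

## 7. Complements

We show by an example that the loci in 1.3 need not come from characteristic zero.

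**7.1.** Assume that $H$ is absolutely almost simple, and let $w$ be as in 3.1. The generic arc at a vertex $x$ was defined without condition 4.1.1. For this arc we have $\mathfrak g_v=\mathfrak h\otimes\mathbb Q_v$.

Indeed, $\mathfrak g_v\subset\mathfrak h\otimes\mathbb Q_v$ by 2.4. The stabilizer of $x$ in $H(\mathbb Q)$ is Zariski dense, and acts on $R_x$ preserving the valuation. By 2.2.1 it normalizes $\mathfrak g_v$, so $\mathfrak g_v$ is an ideal. If it were zero, the generic fibre would be supersingular by 1.2.2. This is impossible, since a straight element of positive length has nonzero Newton point.

**7.2.** Let $H$ be the simply connected group of type $E_7$ over $\mathbb Q$ which is compact at $\infty$, non-split at $p$, and split at all other primes. Its $56$-dimensional representation is given by a module of rank $28$ over the quaternion algebra ramified at $p$ and $\infty$. Thus $H$ acts on the $28$-th power $A_0$ of a supersingular elliptic curve. Since $H(\mathbb R)$ is compact, it preserves a polarization.

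Let $\varpi^\vee$ be the minuscule fundamental coweight and $\alpha^\vee$ the corresponding simple coroot. In the Levi subgroup of type $E_6$ of the split adjoint group, the basic class with invariant $\varpi^\vee-\alpha^\vee$ has Newton point $\varpi^\vee/3$. Its Kottwitz invariant in the adjoint group is nontrivial. By inner twisting [Ko], we get a class for $H$ with this Newton point, and hence an element $w$ as in 3.1.1.

The weights of $\varpi^\vee$ on $N$ are $\pm3/2$, each once, and $\pm1/2$, each $27$ times. So the slopes of $\dot wF$ are $0,\frac13,\frac23,1$, with multiplicities $1,27,27,1$.

By 7.1 and 1.2.2, the locus of the $H$-invariant algebraic classes carries an abelian scheme of dimension $28$ with monodromy of type $E_7$ and geometric generic endomorphism ring $\mathbb Z$. No cocharacter of $\mathbb G_m\cdot H$ acts on $N$ with exactly the weights $0$ and $1$. Hence there is no polarized lifting of $A_0$ to characteristic zero on which these classes are all Hodge classes.
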